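\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\tp}{\widetilde{\mathbb P}}
\newcommand{\bP}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cR}{\mathcal R}
\newcommand{\sA}{\mathsf A}
\newcommand{\Per}{\operatorname{Per}}

\title{The shape of exponentially range-penalized random trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $d\ge2$ and $\mu>0$, embed a uniform plane tree with $n$ edges in $\Z^d$ by simple random walk steps, and weight the result by $e^{-\mu|\cR|}$, where $\cR$ is the set of occupied sites. We prove that, with high probability, $\cR$ is a solid Euclidean ball of radius $R=cn^{1/(d+4)}$, up to a shell of width $R^{1-\beta}$: every site inside the shell is occupied, and no site outside it is. This is the analogue for trees of Bolthausen's conjecture on the random walk penalized by its range.

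We also show that the vertices are spread over the ball according to a deterministic density, the unique minimizer of $\int(\Delta\rho)^2/\rho$. This density is bounded if and only if $d\le15$. From dimension $16$ on it has a power singularity at the centre of the ball, a phenomenon that does not occur for random walk.
\end{abstract}

\tableofcontents

\section{Introduction}

In the classical models of random trees, the weight of a tree is a product over its vertices. Durhuus and \"Unel~\cite{DU}, and then Addario-Berry, Corsini, Maitra and \"Unel~\cite{ACMU}, studied a weight that is not of this form. They give a plane tree $T$ the weight $e^{-\mu h(T)}$, where $h$ is the height. For fixed $\mu>0$, a tree of size $n$ is then compressed to height about $(2\pi^2n/\mu)^{1/3}$.

If every edge is drawn as a step to the right on $\Z$, then $h(T)+1$ is the number of occupied sites. A height penalty is thus a one-dimensional penalty on the space that the tree takes up, and \cite{ACMU} points out how closely the model resembles the one-dimensional walk penalized by its range~\cite{Bou}. For walks, the central question about such penalties concerns higher dimensions: what shape does the compressed object take? Here we answer that question for trees, in every dimension.

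\paragraph{Notations and conventions for trees.}
Trees are finite, rooted and plane. An \emph{embedded tree} is a tree $T$ with a map $S$ from its vertices to $\Z^d$ that sends neighbours to neighbours. The map need not be injective. Its image $\cR$ is the \emph{range}. A tree with $n$ edges has $2n$ corners, and every vertex has at least one. Moving the root to the next corner, without changing $S$, is a bijection on embedded trees with $n$ edges; we call it \emph{rerooting}.

\paragraph{Model definition.}
Fix $d\ge2$ and $\mu>0$. The \emph{range-penalized tree} has the law
\[
\bP_n(T,S)\propto e^{-\mu|\cR|}
\]
on embedded trees with $n$ edges and root at the origin. Equivalently, it is the simple random walk indexed by a uniform plane tree, conditioned to avoid independent traps of density $1-e^{-\mu}$, under the annealed law.

\paragraph{Notation.}
We write $\B(x,r)$ for the open Euclidean ball, $B(x,r)=\B(x,r)\cap\Z^d$, $\B=\B(0,1)$, and $\omega_d$ for the volume of $\B$. For a set, $|\cdot|$ is cardinality in $\Z^d$ and volume in $\R^d$. The positive constants $c,C$ depend only on $d$ and $\mu$, and may change at each occurrence. Asymptotic estimates are claimed for large $n$.

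\subsection{The shape of the range}

Define
\begin{equation}\label{eq:Lambda}
\Lambda=\sup\big\{\lambda:\ \text{some $f\in C^2(\B)$ satisfies }2\Delta f+f^2+\lambda\le0\text{ on }\B\big\},
\end{equation}
which is positive and finite (Appendix~\ref{app:FK}), and set
\[
R=\Big(\frac{\Lambda n}{4d^3\mu\,\omega_d}\Big)^{1/(d+4)}.
\]

\begin{theorem}[The range is a ball]\label{thm:shape}
There is $\beta>0$ such that, for all large $n$, with $\bP_n$-probability at least $1-\exp(-R^\beta)$ there is $x\in\R^d$ with
\[
B\big(x,R-R^{1-\beta}\big)\subset\cR\subset B\big(x,R+R^{1-\beta}\big).
\]
\end{theorem}

The outer inclusion is proved in Section~\ref{sec:outer} and the inner one in Section~\ref{sec:inner}.

\subsection{The distribution of mass inside the ball}

For a probability measure $\nu$ on $\R^d$, let
\[
I(\nu)=\sup_{f\in C_c^\infty(\R^d)}\int(-2\Delta f-f^2)\,d\nu .
\]
If $I(\nu)$ is finite, then $\nu$ has a density $\rho$ and $I(\nu)=\int(\Delta\rho)^2/\rho$. Let $X_n$ be the centre of the smallest closed ball containing $\cR$.

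\begin{theorem}[Limiting density]\label{thm:density}
Among probability measures on $\overline\B$, the functional $I$ has a unique minimizer $\rho_*(x)\,dx$, and its minimum is $\Lambda$. On $\B\setminus\{0\}$ the function $\rho_*$ is smooth, positive, radial and nonincreasing. Under $\bP_n$,
\[
\frac1{n+1}\sum_{u\in T}\delta_{(S(u)-X_n)/R}\longrightarrow\rho_*(x)\,dx
\]
weakly, in probability. Moreover, $X_n/R$ converges in distribution to $\rho_*(x)\,dx$.
\end{theorem}

\begin{theorem}[Sixteen is a critical dimension]\label{thm:16}
If $d\le15$, then $\rho_*$ is bounded and smooth on $\B$. If $d\ge16$, then
\[
\rho_*(x)\ge c|x|^{-\gamma}\quad\text{for }0<|x|\le\tfrac14,\qquad\text{where }\gamma=\frac{d-2+\sqrt{d^2-20d+68}}2 .
\]
\end{theorem}

Both theorems are proved in Section~\ref{sec:density}, using Appendix~\ref{app:density}.

\begin{remark}
For $d=16$ we have $\gamma=8$. The central ball of radius $\varepsilon R$ then has a fraction $\varepsilon^{16}$ of the volume, but asymptotically carries a fraction at least $c\varepsilon^8$ of the vertices. For the penalized random walk, the optimal density is the square of a Dirichlet eigenfunction, which is bounded in every dimension.
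\end{remark}

\subsection{Related work and discussion}

For the random walk penalized by its range, Donsker and Varadhan~\cite{DV} found the leading asymptotics of the partition function. The shape was settled much later. Sznitman~\cite{Szn} and Bolthausen~\cite{Bol} treated dimension two, and Povel~\cite{Pov} proved confinement for Brownian motion in higher dimensions. Bolthausen's conjecture that the range fills a ball for $d\ge3$ was proved by Berestycki and Cerf~\cite{BC} and by Ding, Fukushima, Sun and Xu~\cite{DFSX}. The difficulty is that a single hole, or a thin protrusion, costs far less than the error in the known estimates of the partition function. The same difficulty arises here.

For trees, Le Gall and Lin~\cite{LGL1,LGL2} determined the size of the range without a penalty, and Le Gall~\cite{LG} studied the probability of avoiding one site. Bouttier, Di Francesco and Guitter~\cite{BDG} solved the model of trees embedded in an interval of $\Z$. Dembo, M\"orters and Sheffield~\cite{DMS} proved large deviation principles for tree-indexed chains on a fixed finite state space. We know of no earlier shape theorem for range-penalized trees in any dimension $d\ge2$.

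Our overall plan comes from the random walk literature, especially \cite{DFSX}: coarse-grain the traps, apply a stable isoperimetric inequality, and remove traps from a ball chosen by a doubling argument. For walks, this plan rests on the Dirichlet eigenvalue. For trees, the eigenvalue is replaced by a quantity attached to a nonlinear equation. The formula for that quantity is known in free probability; it is a case of Lehner's formula~\cite{Leh}, and appears in the form used here in~\cite{BBvH}. Comparisons of moments with norms, of the kind in Proposition~\ref{prop:spectral}, also appear in~\cite{BCSvH}. We include direct proofs of both.

Three further ingredients carry the argument: a stable Faber--Krahn inequality for $I$ (Proposition~\ref{prop:FK}), a linear treatment of confinement on the space of paths (Proposition~\ref{prop:outer}), and a lower bound on the cost of an arbitrary set of traps (Lemma~\ref{lem:price}). The first uses Talenti's level set method~\cite{Tal}. The proof of Theorem~\ref{thm:16} adapts arguments of Joseph and Lundgren~\cite{JL} and of Crandall and Rabinowitz~\cite{CR}; the number $16$ is the Joseph--Lundgren threshold for a quadratic nonlinearity.

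We keep $\mu$ fixed and do not optimize $\beta$. We also leave open whether the singularity in Theorem~\ref{thm:16} changes the order of the height of the tree.

\paragraph{Organization of the rest of the paper.}
Section~\ref{sec:encoding} counts embedded trees in a given set. Section~\ref{sec:clearing} shows that the traps leave an approximately spherical clearing. Sections~\ref{sec:outer} and~\ref{sec:inner} prove Theorem~\ref{thm:shape}, and Section~\ref{sec:density} treats the density. The two appendices contain the analysis in $\R^d$ and do not depend on the other sections.

\section{Encoding embedded trees with walks}\label{sec:encoding}

Let $P$ be the transition operator of simple random walk, and let $D\subset\Z^d$ be finite. Let $a_n^D(x)$ be $(8d)^{-n}$ times the number of embedded trees with $n$ edges, root at $x$ and range in $D$. Set
\[
A_n(D)=\sum_xa_n^D(x),\qquad v_z^D(x)=\frac12\sum_{n\ge0}a_n^D(x)z^n .
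\]
In particular $v_z^D=0$ off $D$.

For $x\in D$, let $\Gamma_x^D$ be the tree whose vertices are the nearest-neighbour paths $(\gamma_0=x,\dots,\gamma_k)$ in $D$, each joined to its one-step extensions. Its root $o$ is the trivial path. Let $\sA$ be $(8d)^{-1/2}$ times its adjacency operator. Follow the contour of an embedded tree, and at each step record the positions along the ancestral line of the current vertex. This is a bijection onto the closed walks from $o$ in $\Gamma_x^D$, so
\begin{equation}\label{eq:moment}
a_n^D(x)=\langle\delta_o,\sA^{2n}\delta_o\rangle .
\end{equation}

For a probability measure $\rho$ on $\Z^d$, define its \emph{energy}
\[
\cE(\rho)=\sum_x\big(\sqrt{\rho(x)}-\sqrt{P\rho(x)}\big)^2=2-2\sum_x\sqrt{\rho(x)P\rho(x)} .
\]
Let $\cE(D)$ be the minimum of $\cE(\rho)$ over $\rho$ supported in $D$, and let $\theta(D)=1-\cE(D)/2$. We only consider sets $D$ containing two adjacent sites, since otherwise $A_n(D)=0$ for $n\ge1$. Then $(2d)^{-1/2}\le\theta(D)\le1$.

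The inequality $2\sqrt{\rho P\rho}\le(1+F)P\rho+\rho/(1+F)$ shows that, for $|F|\le1/2$,
\begin{equation}\label{eq:test}
\cE(\rho)\ge\Big\langle\rho,\ F-PF-\frac{F^2}{1+F}\Big\rangle .
\end{equation}

\begin{lemma}\label{lem:super}
If $v_z^D$ is finite, then $zPv_z^D+1/v_z^D=2$ on $D$. If $h\ge0$ is positive on $D$ and satisfies $zPh+1/h\le2$ there, then $v_z^D\le h$.
\end{lemma}

\begin{proof}
Let $v^{(k)}$ be the part of the series $v_z^D$ coming from trees of height less than $k$. Then $v^{(0)}=0$, and decomposing at the root gives $v^{(k+1)}=\frac12\sum_{j\ge0}(zPv^{(k)}/2)^j$ on $D$. The first claim follows by monotone convergence, and the second by induction.
\end{proof}

\begin{proposition}[Counting trees in a set]\label{prop:spectral}
Let $\theta=\theta(D)$ and $z=\theta^{-2}$. Then $1/2\le v_z^D\le4d$ on $D$, $\|\sA\|\le\theta$, and for all $n\ge3$,
\begin{equation}\label{eq:count}
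(162n^2)^{-3}\,\theta^{2n}\le A_n(D)\le|D|\,\theta^{2n}.
\end{equation}
\end{proposition}

\begin{proof}
Let $h$ range over the functions that are positive on $D$ and zero elsewhere. The expression $\langle\rho,Ph+1/h\rangle$ is convex in $h$ and linear in $\rho$. By the minimax theorem,
\[
\inf_h\max_D\,(Ph+1/h)=\max_\rho\inf_h\sum_D(hP\rho+\rho/h)=2\theta .
\]
For $s>0$, the function $s^{-1/2}h$ satisfies the inequality in Lemma~\ref{lem:super} at parameter $s$ exactly when $Ph+1/h\le2s^{-1/2}$. Hence $v_s^D$ is finite for $s<z$, and is somewhere infinite for $s>z$.

When $v_s^D$ is finite, $sPv_s^D<2$ on $D$. Thus $v_s^D\le4d/s$ at sites with a neighbour in $D$, while $v_s^D=1/2$ at isolated sites. Letting $s\uparrow z$ gives the bounds on $v_z^D$. The function $h=v_z^D/\theta$ therefore satisfies
\begin{equation}\label{eq:dual}
Ph+1/h=2\theta\quad\text{on }D .
\end{equation}
It follows that $\psi(\gamma)=\prod_{i=1}^k\big(h(\gamma_i)/\sqrt{2d}\big)$ satisfies $\sA\psi\le\theta\psi$. The Schur test gives $\|\sA\|\le\theta$, and hence the upper bound in \eqref{eq:count}.

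For the lower bound, we claim that the contour of a tree with $N\ge3$ edges has a segment that is the contour of a tree with between $N/3$ and $2N/3$ edges. Take a deepest vertex with more than $2N/3$ edges above it. Consider its branches, each consisting of an edge to a child and the subtree of that child. If a branch has at least $N/3$ edges, use it, without its first edge if it has more than $2N/3$. Otherwise use the shortest initial run of branches with at least $N/3$ edges. This proves the claim.

Put $m_N=\max_xa_N^D(x)$. Cutting out such a segment, and recording its length and position, gives
\[
m_N\le2N^2\max_{N/3\le k\le2N/3}m_km_{N-k}.
\]
So $\tilde m_N=162N^2m_N$ satisfies $\tilde m_N\le\max_k\tilde m_k\tilde m_{N-k}$, with the same range of $k$. By induction, $\tilde m_N^{1/N}\le\max_{n/3\le k\le n}\tilde m_k^{1/k}$ for all $N\ge n$. We showed above that $\limsup m_N^{1/N}=\theta^2$. Hence $m_k\ge\theta^{2k}/(162n^2)$ for some $k\in[n/3,n]$. Finally, \eqref{eq:moment}, the spectral theorem and Jensen's inequality give $m_n\ge m_k^{n/k}$.
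\end{proof}

\section{The partition function, and the clearing}\label{sec:clearing}

Put $\kappa=1/(16d^2)$ and $V=\mu\omega_dR^d$. The definition of $R$ says that
\begin{equation}\label{eq:balance}
\kappa\Lambda nR^{-4}=\tfrac d4V .
\end{equation}
Partition $\Z^d$ into cubic \emph{boxes} of side $\ell=\lfloor R^{9/10}\rfloor$.

\subsection{Two estimates on the energy}

\begin{lemma}\label{lem:ball}
We have $\cE(B(0,R))\le\kappa R^{-4}(\Lambda+R^{-c})$.
\end{lemma}

\begin{proof}
Let $D=B(0,R)$, $z=\theta(D)^{-2}\ge1+\cE(D)$, $v=v_z^D$ and $F=v-1$. Lemma~\ref{lem:super} gives
\begin{equation}\label{eq:F}
F-PF=F^2/v+(z-1)Pv\quad\text{on }D .
\end{equation}
Let $\chi(x)=(1-|x|^2/R^2)_+$, so that $|\chi^4-P\chi^4|\le C(R^{-2}\chi^2+R^{-4})$. Multiply \eqref{eq:F} by $\chi^4$ and sum. Since $v\le4d$, we obtain $\sum\chi^4F^2\le CR^{-2}\sum\chi^2|F|+CR^{d-4}$. By Cauchy--Schwarz, $\sum\chi^4F^2\le CR^{d-4}$.

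Let $\varepsilon$ be a small negative power of $R$, and let $k_\varepsilon$ be a standard mollifier supported in $\B(0,\varepsilon)$. For $G$ on $\Z^d$, write $\widehat G(y)=R^{-d}\sum_xk_\varepsilon(y-x/R)G(x)$. By the last bound, $f=4dR^2\widehat F$ and its derivatives up to order four are at most $\varepsilon^{-C}$ in absolute value on $\B(0,1-2\varepsilon)$.

On $\B(0,1-3\varepsilon)$, both $\widehat v$ and $\widehat{Pv}$ equal $1+O(\varepsilon^{-C}/R)$, and $\widehat{F^2/v}\ge\widehat F^2/\widehat v$ by Cauchy--Schwarz. Smoothing \eqref{eq:F} and using Taylor's formula gives, on this ball,
\[
-2\Delta f-f^2\ge(1-\varepsilon^{-C}/R)\,\kappa^{-1}R^4\cE(D)-\varepsilon^{-C}/R .
\]
By \eqref{eq:Lambda} and scaling, the right side is at most $\Lambda(1-3\varepsilon)^{-4}$. Taking $\varepsilon=R^{-c}$ with $c$ small finishes the proof.
\end{proof}

\begin{lemma}[Discrete Faber--Krahn inequality]\label{lem:FK}
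For every $a>0$ there is $a'>0$ such that the following holds for each fixed $M$ and all large $R$. Let $R/M\le r\le MR$, let $W$ be a union of boxes with $|W|\le\omega_dr^d$, and let $\rho$ be a finitely supported probability measure with $\rho(W)\ge1-R^{-a}$. Then
\[
\cE(\rho)\ge\kappa r^{-4}(\Lambda-R^{-a'}).
\]
If also $\cE(\rho)\le\kappa r^{-4}(\Lambda+R^{-a})$, then $|W\triangle B(x,r)|\le R^{d-a'}$ for some $x$.
\end{lemma}

\begin{proof}
Let $W^+\subset\R^d$ be the $R^{4/5}$-neighbourhood of $W$. Its volume is at most $(1+CR^{-1/10})|W|\le\omega_ds^d$, where $s=r(1+CR^{-1/10})$. Let $Y$ have law $\rho$, and let $N$ be an independent standard Gaussian vector. Let $\tilde\rho$ be the density of $(Y+R^{7/10}N)/s$. With $\eta=R^{-\min(a,1/10)/2}$, this density gives mass at least $1-\eta$ to $W^+/s$.

Given a measurable $h$ with $|h|\le1/\eta$, put $f(y)=\E\,h(y+R^{7/10}N/s)$. Its fourth derivatives are $O(R^{6/5}/\eta)$. Apply \eqref{eq:test} with $F(x)=f(x/s)/(4ds^2)$. Taylor's formula and Jensen's inequality give
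\[
\kappa^{-1}s^4\cE(\rho)+R^{-1/2}\ge\E\big[(-2\Delta f-f^2)(Y/s)\big]\ge\int(-2h\Delta\tilde\rho-h^2\tilde\rho).
\]
Both claims now follow from Proposition~\ref{prop:FK}, applied to $\tilde\rho$ and $W^+/s$.
\end{proof}

\subsection{The environment seen by the tree}

Let $Q=[-2n,2n]^d\cap\Z^d$. Under $\pr$, let $D$ contain each site of $Q$ independently with probability $e^{-\mu}$. All sites of $\Z^d\setminus D$ are called \emph{traps}. Consider pairs consisting of a set $D$ and an embedded tree with $n$ edges and range in $D$, rooted anywhere. Let $\tp$ be the law that gives each pair a probability proportional to $\pr(D)$.

Under $\tp$, the law of $D$ is proportional to $\pr(D)A_n(D)$, and the tree is uniform given $D$. The law of the tree modulo translation is proportional to $e^{-\mu|\cR|}$ times the number of its translates that fit in $Q$. That number lies between $(2n+1)^d$ and $(4n+1)^d$. Hence
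\begin{equation}\label{eq:transfer}
\bP_n\le2^d\,\tp\quad\text{on translation invariant events.}
\end{equation}

Call a box \emph{clear} if it contains at most $R^{-1/10}\ell^d$ traps, and \emph{sparse} if it contains at most $(1-e^{-\mu})\ell^d/2$ traps. Let $U\subset U'$ be the unions of the clear boxes and of the sparse boxes.

Measures of small energy live on $U$. Indeed, let $\rho$ be a probability measure on $D$ and let $H=((1+P)/2)^{\ell^2}$. By Cauchy--Schwarz, $\|\rho-P\rho\|_1\le2\cE(\rho)^{1/2}$, so $\|\rho-H\rho\|_1\le\ell^2\cE(\rho)^{1/2}$. The local limit theorem gives $H(x,y)\ge c\ell^{-d}$ for $x,y$ in the same box. Thus $H\rho$ gives the traps mass at least $cR^{-1/10}\rho(U^c)$, while $\rho$ gives them none. Therefore
\begin{equation}\label{eq:mass}
\rho(U^c)\le CR^{-1/10}\big(R^4\cE(\rho)\big)^{1/2}.
\end{equation}

\begin{proposition}[The clearing]\label{prop:good}
There is $b\in(0,1/20)$ such that, with $\tp$-probability at least $1-e^{-R}$,
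\begin{equation}\label{eq:good}
\cE(D)\le\kappa R^{-4}(\Lambda+R^{-b})\quad\text{and}\quad|U\triangle B(x_D,R)|+|U'\setminus U|\le R^{d-b}\ \text{ for some }x_D .
\end{equation}
\end{proposition}

\begin{proof}
Restricting to the event $B(0,R)\subset D$, and using \eqref{eq:count}, \eqref{eq:balance} and Lemma~\ref{lem:ball}, we find $c_0\in(0,1/2)$ with
\[
\E A_n(D)\ge\exp\big(-(1+\tfrac d4+R^{-c_0})V\big).
\]
Under $\pr$, a box is clear with probability at most $\exp(-(1-CR^{-1/10}\log R)\mu\ell^d)$, and sparse with probability at most $\exp(-c\ell^d)$. At most $n^C$ boxes meet $Q$, and only these can be sparse. A union bound gives
\[
\pr\big(|U|=i,\ |U'\setminus U|=j\big)\le\exp\big(-(1-R^{-1/11})\mu i-cj\big).
\]
Also $A_n(D)\le|Q|e^{-n\cE(D)}$. Sum over the at most $n^C$ values of $(i,j)$. Outside an event of $\tp$-probability $n^C\exp(-R^{-c_0}V)\le e^{-R}$, we get
\begin{equation}\label{eq:budget}
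(1-R^{-1/11})\mu|U|+c|U'\setminus U|+n\cE(D)\le(1+\tfrac d4+2R^{-c_0})V .
\end{equation}

Assume \eqref{eq:budget}, and write $|U|=s\omega_dR^d$. Then $s\le C$ and $\cE(D)\le CR^{-4}$. By \eqref{eq:mass}, Lemma~\ref{lem:FK} applies to $U$ and a minimizer $\rho$ for $D$, with $a=1/11$. Using it with $r=R/M$ for a large constant $M$ shows that $s\ge c$. Using it with $r=s^{1/d}R$ then gives
\[
n\cE(D)\ge(1-R^{-c})\tfrac d4s^{-4/d}V .
\]
The function $s+\frac d4s^{-4/d}$ has a unique, nondegenerate minimum $1+\frac d4$ at $s=1$. So \eqref{eq:budget} forces $|s-1|\le R^{-c}$, $|U'\setminus U|\le R^{d-c}$ and $\cE(D)\le\kappa R^{-4}(\Lambda+R^{-c})$. The second part of Lemma~\ref{lem:FK} supplies $x_D$.
\end{proof}

From now on $b$ is fixed. We call $D$ \emph{good} if it satisfies \eqref{eq:good}, and we fix a choice of $x_D$ for each good $D$.

\section{Confinement}\label{sec:outer}

A tree rooted far from the clearing may reach it along many branches at once. The contour walk has only one first entrance, and after that entrance the bound $\|\sA\|\le\theta$ suffices.

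\begin{proposition}\label{prop:outer}
Let $D$ be good and $s=R^{1-b/(4d)}$. Then $\tp\big(\cR\not\subset B(x_D,R+s)\mid D\big)\le\exp(-R^c)$.
\end{proposition}

\begin{proof}
Let $D'=D\setminus B(x_D,R)$, $L=R^{1-b/(2d)}$ and $\theta=\theta(D)$. Then $L\gg\ell$ and $L^d\gg R^{d-b}$. Boxes outside $U'$ contain a positive fraction of traps, and all but $R^{d-b}$ sites of $U'$ lie in $B(x_D,R)$. Hence every ball of radius $L$ contains at least $cL^d$ sites outside $D'$.

Let $(Y_k)$ be simple random walk, and let $\tau$ be its exit time from $D'$. By the local limit theorem and the maximal inequality, from any site the walk has probability at least $c$ of leaving $D'$ within $2L^2$ steps and before moving a distance $CL$. Iterating gives, for all $y$,
\begin{equation}\label{eq:exit}
\E_y\tau\le\Theta:=CL^2,\qquad\pr_y\Big(\max_{k<\tau}|Y_k-y|\ge s-1\Big)\le Ce^{-cs/L}.
\end{equation}

Put $\alpha=1/(16\Theta^2)$, $z=1+\alpha/2$ and $h(y)=1-\alpha(2\Theta-\E_y\tau)$. On $D'$,
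\[
2-Ph-1/h=h-Ph-(h-1)^2/h\ge\alpha-8\alpha^2\Theta^2=\alpha/2 .
\]
As $h\le1$, this gives $zPh+1/h\le2$ on $D'$. By Lemma~\ref{lem:super}, and since $\cE(D)\le CR^{-4}\ll L^{-4}$,
\begin{equation}\label{eq:barrier}
v_z^{D'}\le1-\alpha\Theta\le z^{-1/2},\qquad z\theta^2\ge e^{c/L^4}.
\end{equation}

Fix $y\in D\setminus B(x_D,R+s)$. Let $\sA$ be the operator on $\Gamma_y^D$, and let $\sA'$ be the operator on its subtree $\Gamma_y^{D'}$. Let $\partial$ be the set of paths in $\Gamma_y^{D'}$ whose endpoint has a neighbour in $D\setminus D'$. Split each walk counted by \eqref{eq:moment} just before its first exit from $\Gamma_y^{D'}$. Since $\|\sA\|\le\theta$,
\begin{equation}\label{eq:duhamel}
a_n^D(y)\le a_n^{D'}(y)+\sum_{j<2n}\theta^{2n-j}\,\big\|\mathbf 1_\partial\,\sA'^{\,j}\delta_o\big\|_2 .
\end{equation}

Let $\gamma\in\Gamma_y^{D'}$ have length $k$. Decompose a walk from $o$ to $\gamma$ at its last visits to the ancestors of $\gamma$. With \eqref{eq:barrier}, this gives
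\[
\sum_{j\ge0}z^{j/2}\sA'^{\,j}(o,\gamma)=\Big(\frac z{8d}\Big)^{k/2}\prod_{i=0}^k2v_z^{D'}(\gamma_i)\le2(2d)^{-k/2}.
\]
Now $\theta^{-j}\le z^{j/2}$, and $\sA'^{\,j}(o,\gamma)=0$ unless $k\le j$. So for $j<2n$, \eqref{eq:exit} yields
\[
\theta^{-2j}\big\|\mathbf 1_\partial\,\sA'^{\,j}\delta_o\big\|_2^2\le4\sum_{k<2n}\pr_y\big(k<\tau,\ |Y_k-y|\ge s-1\big)\le Cne^{-cs/L}.
\]
Also $a_n^{D'}(y)\le2z^{-n}\le2\theta^{2n}e^{-cn/L^4}$. Thus \eqref{eq:duhamel} gives $a_n^D(y)\le\theta^{2n}\exp(-R^c)$.

Sum over $y$ and divide by $A_n(D)$, using \eqref{eq:count}. Given $D$, the root lies outside $B(x_D,R+s)$ with probability at most $\exp(-R^c)$. By rerooting, the same bound holds for each of the $2n$ corners. A union bound concludes the proof.
\end{proof}

\section{Filling the ball}\label{sec:inner}

\subsection{The cost of a set of traps}

We use the following result of Lalley and Shao~\cite[Theorem 1 and Remark 3]{LS}. Consider a critical branching random walk on $\Z$ with centred bounded steps, whose step and offspring laws have positive variance and whose offspring law has a finite third moment. The probability that it ever reaches $[w,\infty)$ from $0$ is asymptotic to a constant times $w^{-2}$.

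Now $v_1^D(x)$ is the probability that branching random walk from $x$, with geometric offspring law of mean one, stays in $D$. Applying the result to each coordinate shows that
\begin{equation}\label{eq:LS}
v_1^D(x)\ge1-Cw^{-2}\quad\text{whenever }B(x,w/2)\subset D .
\end{equation}

\begin{lemma}\label{lem:price}
Let $D\subset D^+$ be finite sets, and let $\rho$ minimize the energy on $D$. Let $K\subset D^+\setminus D$ have $k\ge1$ elements. Suppose that $w\ge C$, and that every $y\in K$ satisfies $B(y,w)\subset D^+$ and $\rho(B(y,w/4))\ge m$. Then
\[
\cE(D)-\cE(D^+)\ge c\,m\,w^{-d-2}\,k^{1-2/d}.
\]
\end{lemma}

\begin{proof}
Write $G=\cE(D)-\cE(D^+)=2\theta(D^+)-2\theta(D)$. Let $h$ be the solution of \eqref{eq:dual} for $D^+$; it satisfies $v_1^{D^+}\le h\le C$. Integrating \eqref{eq:dual} against $\rho$ gives
\[
G=\sum_{D^+}\Big(hP\rho+\frac\rho h-2\sqrt{\rho P\rho}\Big)=\sum_{D^+}\frac{(h\sqrt{P\rho}-\sqrt\rho)^2}h .
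\]
So $\xi=(h\sqrt{P\rho}-\sqrt\rho)_+$ satisfies $\sum\xi^2\le CG$.

Let $N=\bigcup_{y\in K}B(y,w/2)$ and $P_N(x,x')=\mathbf 1_N(x)P(x,x')$. By \eqref{eq:LS}, $h\ge q:=1-Cw^{-2}$ on $N$. Hence $q\sqrt{P_N\rho}\le\sqrt\rho+\xi$ everywhere. Minkowski's inequality for the measure $P_N^j(y,\cdot)$ gives
\[
q\sqrt{P_N^{j+1}\rho(y)}\le\sqrt{P_N^j\rho(y)}+\sqrt{P^j(\xi^2)(y)} .
\]
For $y\in K$ we have $\rho(y)=0$, so iteration yields
\[
q^t\sqrt{P_N^t\rho(y)}\le\sum_{j<t}\sqrt{P^j(\xi^2)(y)} .
\]

Let $t=\lceil w^2\rceil$. The standard lower bound for the walk killed outside a ball gives $(P_N^t+P_N^{t+1})(y,x)\ge cw^{-d}$ for $x\in B(y,w/4)$. Also $q^{t+1}\ge c$. Therefore
\begin{equation}\label{eq:pointwise}
c\sqrt{mw^{-d}}\le\sum_{j\le t}\sqrt{P^j(\xi^2)(y)}\qquad\text{for all }y\in K .
\end{equation}
Since $P$ is symmetric and $d\ge2$,
\[
\sum_{y\in K}P^j(\xi^2)(y)\le CG\max_xP^j(x,K)\le CG\min\big(1,k(j+1)^{-d/2}\big)\le\frac{CGk^{2/d}}{j+1}.
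\]
Taking the $\ell^2(K)$ norm in \eqref{eq:pointwise} gives $c\sqrt{kmw^{-d}}\le\sqrt G\,k^{1/d}w$, which is the claim.
\end{proof}

The next lemma supplies the lower bound $m$.

\begin{lemma}\label{lem:spread}
There is $b_1\in(0,b/(2d))$ such that the following holds with $w=R^{1-b_1}$. Let $D$ be good, and let $\rho$ be a probability measure on $D$ with $\cE(\rho)\le\kappa R^{-4}(\Lambda+2R^{-b})$. Then $\rho(B(y,w/4))\ge R^{-b/(2d)}$ for all $y\in B(x_D,R-w)$.
\end{lemma}

\begin{proof}
Suppose the bound fails at $y$. Let $W$ be $U$ without the boxes contained in $B(y,w/4)$. By \eqref{eq:mass}, $\rho(W)\ge1-R^{-a}$ with $a=b/(4d)$. We have $w\gg\ell$ and $w^d\gg R^{d-b}$, so \eqref{eq:good} gives $|W|\le\omega_dr^d$ with $r=R(1-cR^{-db_1})$. By Lemma~\ref{lem:FK},
\[
\cE(\rho)\ge\kappa R^{-4}(1+cR^{-db_1})(\Lambda-R^{-a'}),
\]
where $a'$ does not depend on $b_1$. This is a contradiction if $db_1<\min(b,a')/2$.
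\end{proof}

\subsection{Removing the traps}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
Let $w$ be as in Lemma~\ref{lem:spread}. For good $D$, let $B_j=B(x_D,R-jw)$, and let $k_j$ be the number of traps in $B_j$. By \eqref{eq:good}, $k_0\le2R^{d-b}$. It follows that $B_1\subset Q$, since otherwise $B_0$ would contain at least $cw^d\gg R^{d-b}$ sites outside $Q$. We will use that, by \eqref{eq:count}, any sets $D_1\subset D_2\subset Q$ satisfy
\begin{equation}\label{eq:ratio}
A_n(D_1)/A_n(D_2)\le n^C\exp\big(-n(\cE(D_1)-\cE(D_2))\big).
\end{equation}

\emph{The inner ball contains no trap.} Let $J=\lceil d^2/b\rceil+2$, and suppose that $D$ is good with $k_J\ge1$. There is $j\in\{1,\dots,J-1\}$ with $k_{j+1}\ge R^{-b/d}k_j$, since otherwise $k_J\le R^{-d}k_1<1$. Take the least such $j$, and put $D^+=D\cup B_j$.

Apply Lemma~\ref{lem:price} with $K$ the set of traps in $B_{j+1}$. By Lemma~\ref{lem:spread} we may take $m=R^{-b/(2d)}$. Since $n\ge cR^{d+4}$ and $w\le R$,
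\[
n\big(\cE(D)-\cE(D^+)\big)\ge cR^{-b/(2d)}k_{j+1}\Big(\frac{R^d}{k_{j+1}}\Big)^{2/d}\ge cR^{3b/(2d)}k_{j+1}\ge cR^{b/(2d)}k_j .
\]
Also $\pr(D)=(e^\mu-1)^{k_j}\pr(D^+)$. With \eqref{eq:ratio}, this gives
\[
\tp(D)\le n^{Ck_j}\exp\big(-cR^{b/(2d)}k_j\big)\,\tp(D^+).
\]
Given $D^+$ and $k=|D^+\setminus D|$, there are at most $|Q|^k$ choices of $D$. Summing over $D^+$ and $k$,
\[
\tp(D\text{ is good and }k_J\ge1)\le\sum_{k\ge1}n^{Ck}\exp\big(-cR^{b/(2d)}k\big)\le\exp(-R^c).
\]

\emph{The inner ball is occupied.} Let $D$ be good with $k_J=0$, and let $y\in B_{J+1}$. Put $G=\cE(D\setminus\{y\})-\cE(D)$. If $G\ge\kappa R^{-4-b}$, then $nG\ge cR^{d-b}$. Otherwise Lemma~\ref{lem:spread} applies to a minimizer for $D\setminus\{y\}$, and Lemma~\ref{lem:price} with $K=\{y\}$ gives $nG\ge cR^{2-b/(2d)}$. In both cases \eqref{eq:ratio} shows that
\[
\tp(y\notin\cR\mid D)=A_n(D\setminus\{y\})/A_n(D)\le e^{-R}.
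\]

Take a union bound over $y$, and combine with Propositions~\ref{prop:good} and~\ref{prop:outer}. With $\tp$-probability at least $1-\exp(-R^c)$, the set $D$ is good and
\begin{equation}\label{eq:sandwich}
B\big(x_D,R-(J+1)w\big)\subset\cR\subset B\big(x_D,R+R^{1-b/(4d)}\big).
\end{equation}
The theorem follows from \eqref{eq:transfer}.
\end{proof}

\section{Proof of the results on the density}\label{sec:density}

\begin{proof}[Proof of Theorems~\ref{thm:density} and~\ref{thm:16}]
Let $D$ be good, and put $\nu_n=(n+1)^{-1}\sum_u\delta_{(S(u)-x_D)/R}$. Fix $f\in C_c^\infty(\R^d)$, and set
\[
h(x)=1+\frac{f((x-x_D)/R)}{4dR^2},\qquad g=h\,(2-Ph).
\]
Give each vertex at $x$ the additional weight $g(x)$. The induction in Lemma~\ref{lem:super}, with $z=1$, shows that $\frac12(8d)^{-n}\sum\prod_ug(S(u))\le h(x)$. Here the sum is over embedded trees with $n$ edges and root at $x$. By Taylor's formula, uniformly in $x$,
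\[
\log g(x)=\kappa R^{-4}\big[(-2\Delta f-f^2)((x-x_D)/R)+o(1)\big].
\]
By \eqref{eq:count} and \eqref{eq:good}, $A_n(D)\ge\exp(-\kappa nR^{-4}(\Lambda+o(1)))$. So for each $\varepsilon>0$, Markov's inequality gives, uniformly over good $D$,
\[
\tp\Big(\int(-2\Delta f-f^2)\,d\nu_n>\Lambda+\varepsilon\ \Big|\ D\Big)\le\exp\big(-\kappa nR^{-4}(\varepsilon-o(1))\big)\longrightarrow0 .
\]

By \eqref{eq:sandwich}, the random measures $\nu_n$ are tight, and every subsequential limit in law is a probability measure on $\overline\B$. Using a countable $C^2$-dense family of functions $f$, we see that every such limit satisfies $I\le\Lambda$ almost surely. In particular, a measure with these properties exists. Proposition~\ref{prop:density} shows that it is unique, that it has $I=\Lambda$, and that its density $\rho_*$ has all the stated properties. Hence $\nu_n\to\rho_*\,dx$ in probability.

On the event \eqref{eq:sandwich} we have $|X_n-x_D|=o(R)$. We may therefore centre at $X_n$, and then pass to $\bP_n$ by \eqref{eq:transfer}.

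Finally, $\bP_n$ is invariant under rerooting modulo translation. So $-X_n$ has the law of $S(u)-X_n$, where $u$ is the vertex at a uniform corner. This vertex is a uniform endpoint of a uniform edge, so it lies within one step of a uniform non-root vertex. Since $\rho_*$ is symmetric, $X_n/R$ converges in law to $\rho_*\,dx$.
\end{proof}

\appendix

\section{A stable Faber--Krahn inequality}\label{app:FK}

Call $f$ a \emph{$\lambda$-supersolution} if $2\Delta f+f^2+\lambda\le0$. By convexity, this property is preserved by averaging over rotations, and by mollification on a smaller ball. The scaling $f\mapsto s^{-2}f(\cdot/s)$ turns $\lambda$ into $\lambda s^{-4}$. The example $f=-|x|^2$ shows that $\Lambda>0$.

Let $f$ be a $\lambda$-supersolution on $\B(0,s)$ with $\lambda\ge0$, and let $\chi=(1-|x|^2/s^2)_+$. Multiply by $\chi^4$, integrate by parts, and use $|\Delta\chi^4|\le Cs^{-2}\chi^2$ with Young's inequality. Doing this on smaller balls and passing to the limit gives
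\begin{equation}\label{eq:L2}
\int(f^2/2+\lambda)\chi^4\le Cs^{d-4}.
\end{equation}
In particular $\Lambda<\infty$.

Write $p(r)=d\omega_dr^{d-1}$. We use the quantitative isoperimetric inequality of Fusco, Maggi and Pratelli~\cite{FMP}: if $E\subset\R^d$ has finite perimeter and volume $\omega_dr^d$, then for some $y$,
\begin{equation}\label{eq:FMP}
|E\triangle\B(y,r)|\le Cr^d\big(\Per(E)/p(r)-1\big)^{1/2}.
\end{equation}
For a finite mixture $\rho$ of Gaussian densities, let $I_M(\rho)$ be the supremum of $\int(-2h\Delta\rho-h^2\rho)$ over measurable $h$ with $|h|\le M$.

\begin{proposition}\label{prop:FK}
There is $c>0$ such that the following holds for all small $\eta>0$. Let $\rho$ be a finite mixture of Gaussian densities, and suppose that $\int_W\rho\ge1-\eta$ for a set $W$ with $|W|\le\omega_d$. Then $I_{1/\eta}(\rho)\ge\Lambda-\eta^c$. If also $I_{1/\eta}(\rho)\le\Lambda+\eta$, then $|W\triangle\B(y,1)|\le\eta^c$ for some $y$.
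\end{proposition}

\begin{proof}
\emph{A radial function.} For small $\varepsilon$, take a radial $(\Lambda-C\varepsilon)$-supersolution on $\B(0,1+4\varepsilon)$, and mollify it at scale $\varepsilon$ with a radial kernel. By \eqref{eq:L2}, the result has $C^2$ norm at most $\varepsilon^{-C}$ on $\B(0,1+2\varepsilon)$. It is radial and superharmonic, hence nonincreasing. Multiply its radial derivative by a cutoff that equals $1$ on $[0,1+\varepsilon]$ and $0$ beyond $1+2\varepsilon$. We obtain a smooth, radial, nonincreasing $f$ on $\R^d$, constant outside $\B(0,2)$, such that
\[
|f|+|\Delta f|\le\varepsilon^{-C}\ \text{ on }\R^d,\qquad-2\Delta f-f^2\ge\Lambda-C\varepsilon\ \text{ on }\B(0,1+\varepsilon).
\]
Since $p(r)|f'(r)|=-\int_{\B(0,r)}\Delta f$, we have $|f'|\ge c$ on $[1/2,1+\varepsilon]$.

\emph{The test function.} Define $r(t)$ by $|\{\rho>t\}|=\omega_dr(t)^d$, and let $\rho^\sharp$ be the symmetric decreasing rearrangement of $\rho$. As $\rho$ is real analytic, its level sets are null. So $H(t)=f(r(t))$ is continuous and nondecreasing, and it is constant near $0$. Take $h=H\circ\rho$, so that $\int h^2\rho=\int f^2\rho^\sharp$.

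The function $\Phi(t)=-\int_{\{\rho>t\}}\Delta\rho$ is continuous. It equals $\int_{\{\rho=t\}}|\nabla\rho|$ at regular values, so it is nonnegative by Sard's theorem. The coarea formula gives $p(r(t))|r'(t)|\ge\int_{\{\rho=t\}}|\nabla\rho|^{-1}$ for almost every $t$. By Cauchy--Schwarz,
\[
\Phi(t)\,p(r(t))\,|r'(t)|\ge\Per(\{\rho>t\})^2 .
\]
Let $\delta(t)=\Per(\{\rho>t\})-p(r(t))\ge0$. Since $\int\Delta\rho=0$,
\[
-\int h\Delta\rho=\int\Phi\,dH\ge\int\Phi H'\,dt\ge\int|f'(r(t))|\big(p(r(t))+2\delta(t)\big)\,dt .
\]
By the layer cake formula, $\int|f'(r(t))|\,p(r(t))\,dt=-\int\rho^\sharp\Delta f$. Hence
\[
\int(-2h\Delta\rho-h^2\rho)\ge\int(-2\Delta f-f^2)\rho^\sharp+4\int|f'(r(t))|\,\delta(t)\,dt .
\]
We have $\int_\B\rho^\sharp\ge1-\eta$, so the first term on the right is at least $\Lambda-C\varepsilon-\varepsilon^{-C}\eta$. Choose $\varepsilon=\eta^{2a}$, where $a\in(0,1/4)$ is a small constant. Then $|h|\le1/\eta$ and
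\begin{equation}\label{eq:deficit}
I_{1/\eta}(\rho)\ge\Lambda-\eta^a+4\int|f'(r(t))|\,\delta(t)\,dt .
\end{equation}
This proves the first claim.

\emph{Stability.} Suppose that $I_{1/\eta}(\rho)\le\Lambda+\eta$. Let $\tau=\eta^{a/2}$ and $s=\max(r(\tau),1/2)$. The set $\{\rho>\tau\}$ has volume at most $\omega_ds^d$ and mass at least $1-\eta'$, where $\eta'=(1+\omega_d)\tau$. Apply the first claim to $s^d\rho(s\,\cdot)$ and $\eta'$. Since $4/\eta'\le1/\eta$, we get $s^4(\Lambda+\eta)\ge\Lambda-\eta'^{\,a}$. Thus $r(\tau)\ge1-C\tau^a$.

For $t\in[\tau/2,\tau]$ we also have $|\{\rho>t\}\setminus W|\le2\eta/\tau\ll\varepsilon$. For these $t$ it follows that
\[
1-C\tau^a\le r(t)\le1+\varepsilon,\qquad|\{\rho>t\}\triangle W|\le C\tau^a .
\]
Now \eqref{eq:deficit} gives $\int_{\tau/2}^\tau\delta(t)\,dt\le C\tau^2$, so $\delta(t)\le C\tau$ for one such $t$. Applying \eqref{eq:FMP} to $\{\rho>t\}$ proves the second claim.
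\end{proof}

\section{The optimal density}\label{app:density}

\begin{proposition}\label{prop:density}
At most one probability measure $\nu$ on $\overline\B$ satisfies $I(\nu)\le\Lambda$. Such a measure has $I(\nu)=\Lambda$. It has a density that is smooth, positive, radial and nonincreasing on $\B\setminus\{0\}$, and that satisfies the conclusions of Theorem~\ref{thm:16}.
\end{proposition}

\begin{proof}
\textbf{Stable solutions.} Let $0<\lambda_k<\Lambda$ increase to $\Lambda$. There is a smooth $\lambda_k$-supersolution on a closed ball of radius $s_k\in(1,2)$ about the origin. Choose a constant $-M_k<0$ below it; this constant is a subsolution. Monotone iteration gives a solution of
\[
-2\Delta f_k=f_k^2+\lambda_k\ \text{ in }\B(0,s_k),\qquad f_k=-M_k\ \text{ on the boundary},
\]
which lies below every supersolution that is at least $-M_k$. It is radial and decreasing. It is also stable:
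\begin{equation}\label{eq:stable}
\int f_k\psi^2\le\int|\nabla\psi|^2\qquad\text{for }\psi\in H_0^1(\B(0,s_k)).
\end{equation}
Indeed, suppose that $-\Delta-f_k$ had a negative principal eigenvalue, with eigenfunction $\varphi>0$. For small $\varepsilon$, the function $f_k-\varepsilon\varphi$ would be a supersolution. Being superharmonic, it would be at least $-M_k$, contradicting minimality.

By \eqref{eq:L2} and monotonicity, the $f_k$ are locally uniformly bounded on $\B\setminus\{0\}$, and $|f_k(r)|\le Cr^{-2}$ for $r\le1/4$. Along a subsequence they converge locally smoothly on $\B\setminus\{0\}$ to a radial nonincreasing solution $f_*$ of $-2\Delta f_*=f_*^2+\Lambda$.

\textbf{The equation for the density.} Let $I(\nu)\le\Lambda$. By the Riesz representation theorem, $-\Delta\nu=g\nu$ for some $g$ with $\int g^2d\nu=I(\nu)$. A distribution whose Laplacian is a finite measure is a locally integrable function, so $\nu=\rho\,dx$. Moreover,
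\[
I(\nu)-\int(g-f_k)^2\rho=\int(-2\Delta f_k-f_k^2)\rho=\lambda_k .
\]
Hence $I(\nu)=\Lambda$, and $g=f_*$ almost everywhere for $\nu$. Setting $f_*=0$ outside $\B$, we have $f_*\rho\in L^1$ and
\begin{equation}\label{eq:linear}
\Delta\rho+f_*\rho=0\quad\text{in the sense of distributions on }\R^d .
\end{equation}

\textbf{Uniqueness and symmetry.} Let $Y$ be a real spherical harmonic with eigenvalue $c_Y\ge0$, and let $u(r)$ be the average of $\rho(r\sigma)Y(\sigma)$ over the unit sphere. By \eqref{eq:linear},
\[
(r^{d-1}u')'=r^{d-1}(c_Yr^{-2}-f_*)u\quad\text{on }(0,\infty).
\]
The right side is locally integrable. So $u$ is $C^1$, and $u(1)=u'(1)=0$.

The choice $Y=1$ gives the spherical average $\rho_0$. It is a nonnegative, nonzero solution of a second order linear equation, hence positive on $(0,1)$. The spherical averages of two admissible densities have zero Wronskian and equal mass, so they coincide.

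Now let $c_Y>0$. The ratio $q=u/\rho_0$ is bounded on $(0,1)$. The function $r^{d-1}\rho_0^2qq'=r^{d-1}q(u'\rho_0-u\rho_0')$ tends to $0$ at $r=1$, and its derivative is at least $c_Yr^{d-3}\rho_0^2q^2$. Therefore
\[
-(q^2)'(r)\ge\frac{2c_Y}{r^{d-1}\rho_0(r)^2}\int_r^1s^{d-3}\rho_0(s)^2q(s)^2\,ds .
\]
Suppose that $q$ is not identically zero. As $q^2$ is nonincreasing, it is bounded away from zero near $0$. Since $|f_*|\le Cr^{-2}$ there, Harnack's inequality gives $\rho_0(s)\ge c\rho_0(r)$ for $s\in[r,2r]$ and small $r$. So $-r(q^2)'$ is bounded away from zero near $0$, contradicting the boundedness of $q$. Thus $\rho=\rho_0$, which proves uniqueness and radial symmetry.

By \eqref{eq:linear}, $-p(r)\rho'(r)=\int_{\B(0,r)}f_*\rho$. This vanishes at $r=0$ and $r=1$, and $f_*$ is nonincreasing on $(0,1)$. So it is nonnegative, and $\rho$ is nonincreasing.

\textbf{Case $d\le15$.} Let $f=\max(f_k,0)$ and $\alpha=2.4$. Use \eqref{eq:stable} with $\psi=f^{\alpha+1}$, and test the equation for $f_k$ against $f^{2\alpha+1}$. This gives
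\[
\int f^{2\alpha+3}\le(\alpha+1)^2\int f^{2\alpha}|\nabla f|^2=\frac{(\alpha+1)^2}{2(2\alpha+1)}\int\big(f^{2\alpha+3}+\lambda_kf^{2\alpha+1}\big).
\]
The last prefactor is $11.56/11.6<1$, so $\int f^{7.8}\le C$ by H\"older's inequality.

Let $m=f_k(0)$. As long as $f_k\ge0$, its equation gives $f_k(r)\ge m-(m^2+\Lambda)r^2/(4d)$. If $m\ge1$, it follows that $f_k\ge m/2$ on $\B(0,cm^{-1/2})$, and so $m^{7.8-d/2}\le C$. As $d/2\le7.5$, the $f_k$ are uniformly bounded near $0$. By elliptic regularity $f_*$ is smooth on $\B$, and by \eqref{eq:linear} so is $\rho$. Being nonincreasing, $\rho$ is bounded.

\textbf{Case $d\ge16$.} The function $H=4(d-4)r^{-2}$ satisfies $-2\Delta H=H^2$. The equation $t(d-2-t)=4(d-4)$ has two real roots $\gamma'<\gamma$, with $2<\gamma'<(d-2)/2$ and $\gamma+\gamma'=d-2$. The function $\psi=r^{-\gamma'}$ solves $\Delta\psi+H\psi=0$ away from the origin.

Put $u=H-f_k$. Then $\Delta u+Hu=(u^2+\lambda_k)/2>0$, so $r^{d-1}(u'\psi-u\psi')$ is increasing. This expression is $O(r^{d-4-\gamma'})$ at $0$, so it is positive. Thus $u/\psi$ increases from its limit $0$ at the origin. We conclude that $f_k<H$, and hence $f_*\le H$.

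Finally, let $\Psi=r^{d-1}(\rho'\psi-\rho\psi')$. Then $\Psi(1)=0$ and $\Psi'=r^{d-1}\rho\psi(H-f_*)\ge0$. Since $\Lambda>0$, the functions $f_*$ and $H$ do not agree on any interval. So $\Psi\le-c$ on $(0,1/2]$, that is,
\[
(\rho/\psi)'\le-cr^{1-d+2\gamma'} .
\]
Integrating from $r\le1/4$ to $1/2$ gives $\rho(r)\ge cr^{2-d+\gamma'}=cr^{-\gamma}$.
\end{proof}

\end{document}
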